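\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{Aone}{Theorem A.1}
\newtheorem*{Atwo}{Theorem A.2}
\newtheorem*{Athree}{Theorem A.3}
\newtheorem*{Afour}{Theorem A.4}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\widehat{\mathbb C}}
\newcommand{\Cr}{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title[Herman Curves and Siegel Disks with Prescribed Combinatorics]
{Rational Maps with Herman Curves or Siegel Disks and Prescribed Combinatorics}
\author{Claude}
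\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Thurston's combinatorial criterion for branched coverings which rotate a circle by an irrational angle and are postcritically finite away from it. The circle may bound a rotation disk, or it may be critical from both sides, in which case the rational map has a Herman curve. The criterion holds for almost every rotation number. It holds for every irrational rotation number as soon as one orbit on the circle is critical from both sides. This extends G. Zhang's theorem on Siegel disks of bounded type.
\end{abstract}

\section{Introduction}

Let $f:S^2\to S^2$ be an orientation-preserving branched covering of degree $d\ge2$, and let $P_f$ be the closure of the forward orbits of its critical values. If $P_f$ is finite and the orbifold is hyperbolic, only a Thurston obstruction can prevent $f$ from being equivalent to a rational map \cite{DH}. G. Zhang \cite{Z1} proved the same when $f$ rotates a disk by an angle of bounded type, has a critical point on its boundary, and is postcritically finite outside it. Wang \cite{W} deduced the corresponding statement for a rotation annulus. Both theorems need bounded type, and both need an open set on which $f$ is a rotation.

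Rotation can also be carried by a single curve. A \emph{Herman curve} of a rational map is an invariant Jordan curve, not contained in the closure of a rotation domain, on which the map is conjugate to an irrational rotation. Yang \cite{Ya} constructed smooth examples. Lim \cite{L1} constructed Herman curves of bounded type with arbitrary critical combinatorics in the simplest configuration, where the only critical points off the curve are two fixed points. Their realization for general rotation numbers is raised as an open problem in \cite{L2}. For polynomial Siegel disks of unbounded type there are the results of Petersen and Zakeri \cite{PZ} and of Zhang \cite{Z3} for almost every rotation number, and the pseudo-Siegel bounds of Dudko and Lyubich \cite{DL} and of Dudko, Luo and R. Zhang \cite{DLZ}.

In this paper we give one criterion which covers Siegel disks and Herman curves, in any configuration and beyond bounded type. Let $\Delta$ be the unit disk, $\T$ the unit circle, and $R_\theta(z)=e^{2\pi i\theta}z$, where $0<\theta<1$ is irrational. Let $E$ be $\overline\Delta$ or $\T$. The components of $S^2-E$ are called its \emph{sides}. A boundary point of a side $\Omega$ is \emph{critical from $\Omega$} if $f$ is injective on none of its neighborhoods in $\overline\Omega$.

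\begin{definition}
The class $R^{top}_\theta(E)$ consists of the orientation-preserving branched coverings $f$ such that
\begin{itemize}
\item[1.] $f|E=R_\theta$,
\item[2.] every side has a boundary point which is critical from that side,
\item[3.] $P_f-E$ is finite.
\end{itemize}
\end{definition}

Thus $R^{top}_\theta(\overline\Delta)$ is the class studied in \cite{Z1}. Put $P=P_f\cup E$. A simple closed curve in $S^2-P$ is \emph{non-peripheral} if each complementary component contains at least two points of $P$. A \emph{Thurston obstruction} is an $f$-stable multicurve in $S^2-P$ whose transition matrix has spectral radius at least $1$.

\begin{definition}
A rational map $g$ realizes $f$ if $\phi\circ f=g\circ\psi$ for orientation-preserving homeomorphisms $\phi,\psi:S^2\to\Sph$ which are isotopic rel $P$ and holomorphic in the interior of $E$.
\end{definition}

Then $\phi(E)$ is a closed Siegel disk with Jordan boundary, or a Herman curve. Let $\theta=[a_1,a_2,\dots]$ have convergents $p_k/q_k$. We measure angles in $\R/\Z$ and write $\|\cdot\|$ for the distance to $\Z$. If $E=\overline\Delta$, put $\delta_k=1$. If $E=\T$, put
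$$\delta_k=\min\|q_k(c-c')\|,$$
where $c$ and $c'$ run over the angles which are critical from the outside and from the inside, respectively. Our arithmetic condition is
\begin{equation}\label{cond}
\sum_{k\le n}e_k=O(n),\qquad\text{where } e_k=\log(2+a_{k+1}\delta_k).
\end{equation}

\begin{thmA}
Let $f\in R^{top}_\theta(E)$ satisfy \eqref{cond}. Then $f$ is realized by a rational map if and only if it has no Thurston obstruction. If $\theta$ is of bounded type, the realization can be chosen with $\phi|\T$ quasisymmetric.
\end{thmA}

The two main cases of \eqref{cond} are the following.

\begin{thmB}
Let $\theta$ be any irrational number and $f\in R^{top}_\theta(\T)$. Suppose that some orbit on $\T$ contains a point which is critical from the outside and a point, possibly the same one, which is critical from the inside. Then $f$ is realized by a rational map if and only if it has no Thurston obstruction.
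\end{thmB}

\begin{thmC}
Suppose that $\log q_n=O(n)$, which is true for almost every $\theta$. Then a map in $R^{top}_\theta(\overline\Delta)$ or $R^{top}_\theta(\T)$ is realized by a rational map if and only if it has no Thurston obstruction.
\end{thmC}

Nothing is assumed in Theorem B about the other critical points on the circle. For an example, prescribe any outer and inner critical angles with multiplicities. Attach to $\T$ the corresponding number of petals at each angle, map each petal homeomorphically onto the opposite side, and let the two remaining faces be branched only at the fixed points $0$ and $\infty$. There are no non-peripheral curves. So every combinatorics of \cite{L1} is realized for almost every $\theta$, and for every irrational $\theta$ if an inner and an outer angle coincide.

Some arithmetic condition is needed in Theorem A, since $e^{2\pi i\theta}z+z^2$ has no Siegel disk when $\theta$ is not a Brjuno number \cite{Yo}. We do not claim that \eqref{cond} is optimal. For disks one expects Herman's condition to be the right one (compare \cite{DLZ}), and we do not prove this. Nor do we treat the uniqueness of the realization.

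Let us sketch the proof. In \S2 we approximate $f$ by maps with a rotation disk, or a thin rotation annulus, of bounded type. These are realized by rational maps $g_i$, by the theorems of Zhang and Wang. In \S3 we bound the geometry of $g_i$ near the rotation domain. Each side carries the Liouville measure on pairs of boundary points. Under one iterate this measure changes by a positive definite kernel. It follows that the mass passing over the critical values, summed over a range of scales, is controlled by the geometry at the two ends of the range (Proposition \ref{window}). Conversely, the geometry at one scale is controlled by a weighted average of that mass (Proposition \ref{capest}). The two estimates together give the bound. In \S4 we show that $\{g_i\}$ is compact, and in \S5 that the limit realizes $f$.

The scheme of approximation, compactness and perturbation is that of \cite[\S2]{Z1}, and the idea of collapsing Wang's rings is Lim's \cite{L1}. The use of non-crossing wide families, and of test regions moved around the curve with bounded degree, comes from \cite{K,DL,L1}. Cross-ratio monotonicity goes back to Herman and \'Swi\k{a}tek \cite{S}; for its use in the external coordinate of a Siegel disk see also \cite{DLi}. The results that we quote are stated in \S6.

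\section{Constructing the Approximating Maps}

In \S\S2--4 we fix $f\in R^{top}_\theta(E)$ which satisfies \eqref{cond} and has no Thurston obstruction.

\subsection{Notations}
Put $\ell_n=|q_n\theta-p_n|$ and $\tau=2^{-1/2}$. Recall that
$$\ell_{n-1}=a_{n+1}\ell_n+\ell_{n+1},\qquad \ell_{n+2}<\ell_n/2,\qquad 1/2<q_{n+1}\ell_n<1.$$
The points $j\theta$, $0\le j<q_{n+1}$, cut $\R/\Z$ into arcs of length $\ell_n$ or $\ell_n+\ell_{n+1}$. For an interval $I$, we write $rI$ for the concentric open interval of length $r|I|$.

We add to $P$ one point of $f^{-1}(\T)$ in each side, and put $Q=P-E$. This creates no obstruction. Indeed, the new points are mapped into the old set $P$, so the transition matrix of a multicurve factors through that of the multicurve obtained by forgetting them.

\subsection{Construction of $f_i$}
Let $\theta_i=[a_1,\dots,a_i,1,1,\dots]$. If $E=\overline\Delta$ (the \emph{disk case}), put $E_i=E$ and $\tilde f_i=f$.

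If $E=\T$ (the \emph{ring case}), put $E_i=\{|\log|z||\le\pi\varepsilon_i\}$, where $0<\varepsilon_i\le\ell_i(\theta_i)$. We modify $f$ in a small disk about each critical point $c\in\T$. There $f^{-1}(\T)$ is a star with $2d_+-1$ sectors outside $\T$ and $2d_--1$ sectors inside, and the local degree is $d_++d_--1$.

If $d_-=1$, push the critical value radially to the outer boundary of $E_i$. If $d_+=1$, push it to the inner boundary. Otherwise split $c$ into two critical points of local degrees $d_+$ and $d_-$, whose values are the outer and the inner end of the radial segment of $E_i$ through $f(c)$. The local model is a primitive of $z^{d_+-1}(z-1)^{d_--1}$. We place it so that the two ends of $\T$ are joined by the lift of $\T$ which passes between the two critical points.

Now a closed annulus close to $\T$ is mapped homeomorphically onto $E_i$, and it has the new critical points on its boundary. Precomposing with a homeomorphism close to the identity and supported near $\T$, we obtain $\tilde f_i$ with $\tilde f_i|E_i=R_\theta$.

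In both cases let $f_i=h_i\circ\tilde f_i$. Here $h_i$ is a homeomorphism close to the identity, equal to $R_{\theta_i-\theta}$ on $E_i$ and supported near $E_i$. We let all these modifications shrink as $i\to\infty$. Then $f_i\to f$ uniformly, $f_i|E_i=R_{\theta_i}$, and each side has the same critical angles for $f_i$ as for $f$. The critical points off $E_i$ are those of $f$ off $E$. The set $P_i=E_i\cup Q$ is forward invariant and contains the critical values.

\begin{lemma}\label{top}
\begin{itemize}
\item[1.] For large $i$, the maps $f_i$ and $f$ have the same stable multicurves, with the same transition matrices.
\item[2.] For every $m\ge1$ and $\eta>0$ there is $\eta'>0$ with the following property. For large $i$, if $U$ is a Jordan disk of diameter less than $\eta'$, then every component of $f_i^{-m}(U)$ is simply connected and has diameter less than $\eta$.
\end{itemize}
\end{lemma}

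\begin{proof}
Every multicurve can be moved off a fixed neighborhood of $E$, and then its preimages under $f$ and $f_i$ coincide. This gives (1). If the diameter bound in (2) failed, a Hausdorff limit would be a non-degenerate continuum collapsed by $f^m$. If a small component had a hole, the hole would be mapped over $S^2-\overline U$, contrary to the equicontinuity of $\{f_i^m\}$.
\end{proof}

By Theorems A.1 and A.2, $f_i$ is realized by a rational map $g_i$:
$$\phi_i\circ f_i=g_i\circ\psi_i.$$
Lifting the equivalence once, we may assume that the isotopy fixes the added points as well. The boundary curves of $\phi_i(E_i)$ are quasi-circles. We normalize $\phi_i$ so that the three points of angles $0,1/3,2/3$ on the outer boundary of $E_i$ have fixed images.

\section{Bounded Geometry Near the Rotation Domain}

In this section $i$ is large and is dropped from the notation. Thus $\theta,a_n,q_n,\ell_n$ refer to $\theta_i$, and $P_i$ is identified with its image in $\Sph$. The numbers $e_k$ still refer to $f$. The corresponding numbers for $\theta_i$ are at most $2e_k$. Constants $C$ depend only on $f$, and on any arguments shown, but never on $i$.

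We fix a small $\sigma>0$ such that distinct critical angles of one side are more than $\sigma$ apart; a further condition on $\sigma$ appears in Lemma \ref{pull}. We also fix $n_0$ with $100\ell_{n_0}\le\sigma$.

\subsection{Chords and excursions}
Let $\Omega$ be a side, $X=\Omega-P$, and $\pi:\HH\to X$ the universal covering. Since $\Omega$ meets $Q$, a lift of $\partial\Omega$ is an open arc of $\partial\HH$. We identify this arc with $\R$ by means of angles. Let $\Cr\subset\R$ be the set of critical angles of $\Omega$.

A \emph{chord} is an ordered pair $(x,y)$ of distinct points of $\partial\HH$. If $x,y\in\R$, its \emph{span} is the interval between them and its \emph{length} is $|x-y|$. Otherwise its length is infinite. The \emph{mass} of a set of chords is its Liouville measure $L=|d\xi||d\eta|/|\xi-\eta|^2$, computed in the conformal coordinate of $\HH$. It is symmetric and invariant under integer translations. For four arcs in cyclic order with disjoint interiors, Ptolemy's identity gives
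\begin{equation}\label{cross}
\min\{L(I_1\times I_3),\,L(I_2\times I_4)\}\le\log2 .
\end{equation}
For intervals $I\Subset J\subset\R$ we write $[I:J]=L(I\times(\partial\HH-J))$.

Suitably normalized, the Brownian excursion measure of $\HH$ has endpoint distribution $L$; see \cite[Chapter 5]{La}. Equivalently, $L(I\times A)$ is the flux through $I$ of the harmonic measure $\omega(\cdot,A)$. The closed set $B=\pi^{-1}(g^{-1}(P))\subset\HH$ does not accumulate on $\R-\Cr$. Let $N\le L$ be the endpoint distribution of the excursions which hit $B$, and put $\nu(I)=N(I\times\partial\HH)$.

\begin{lemma}\label{one}
Let $J\subset\R-\Cr$ be an open interval.
\begin{itemize}
\item[1.] If $I\Subset J$, then $[I+\theta:J+\theta]\ge[I:J]+N(I\times J)$.
\item[2.] If $S\subset J\times J$ is a set of chords, then $L(S+\theta)+N(S)\le L(S)$.
\item[3.] If $I,I'$ lie on opposite sides of $c\in\Cr$ and within distance $\sigma$ of it, then $L((I+\theta)\times(I'+\theta))\le\nu(I)$.
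\item[4.] If $D_1,\dots,D_p\Subset\R-\Cr$ are disjoint intervals with union $D$, then
$$N(D\times D)\le3\sum_jN(D_j\times D_j)+3p^2 .$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y$ be the component of $g^{-1}(X)$ adjacent to $\pi(J)$. Then $Y\subset X$, and $g:Y\to X$ is a covering. So there is a holomorphic map $G:\HH\to\HH-B$ with $g\circ\pi\circ G=\pi$, which continues across $J+\theta$ and sends $x+\theta$ to $x$ there. Let $\omega'(z,A)$ be the probability that Brownian motion from $z$ leaves $\HH-B$ through $A$. For $A\subset J$ the maximum principle gives
$$\omega'(G(z),A)\ge\omega(z,A+\theta).$$
If $A=J$, both sides equal $1$ on $I+\theta$, and comparing fluxes gives (1). If $A$ is disjoint from $I$, both sides vanish on $I+\theta$. This gives (2) for $S=I\times A$, and hence in general.

For (3), let $J$ be the component of $\R-\Cr$ containing $I$. As $x$ passes $c+\theta$, the boundary values of $\pi\circ G$ follow an edge of $g^{-1}(\partial\Omega)$ which enters $\Omega$ at $c$. They can return to $\partial\Omega$ only when $x-\theta$ is critical. Hence at all but finitely many points of $I'+\theta$, the map $G$ has boundary values on arcs of $B$. The probability of hitting $B$ from $G(z)$ is therefore at least $\omega(z,I'+\theta)$. Compare the fluxes through $I+\theta$.

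The density of $N$ is the mixed normal derivative of the difference of the Green functions of $\HH$ and $\HH-B$. This difference is a positive semi-definite kernel, because its quadratic form is the Green energy of the balayage onto $B$. So the matrix $x_{jk}=N(D_j\times D_k)$ is positive semi-definite. Join $j\ne k$ by an edge if $x_{jk}>1$. By \eqref{cross} no two edges cross, so the graph is outerplanar and can be colored by cube roots of unity $\zeta_j$. Summing over ordered pairs,
$$0\le\sum_{j,k}x_{jk}\operatorname{Re}\zeta_j\overline{\zeta_k}\le\sum_jx_{jj}-\frac12\sum_{\rm edges}x_{jk}+p^2 .$$
This gives (4). (The last step is the argument of Hoffman's bound for the chromatic number.)
\end{proof}

\subsection{Levels and bridges}
For $n\ge n_0$ let $w_n$ be the supremum of $[I:7I]$ over all sides and all intervals $I$ of length $\ell_n$. For any interval $D$,
\begin{equation}\label{long}
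L\{(x,y):x\in D,\ \text{length}\ge4\ell_n\}\le(1+|D|/\ell_n)\,w_n .
\end{equation}
For $k>n_0$, a chord has \emph{level $k$} if its length lies in $[4\ell_k,4\ell_{k-1})$. Let $m_k$ be the mass of the level $k$ chords whose span contains $c+\theta$, summed over the sides and over $c\in\Cr\cap[0,1)$.

For fixed $i$ the sequences $w_n$ and $m_k$ are bounded. Indeed, $\partial\Omega$ is a quasi-circle, so the angle is a quasisymmetric function of the conformal coordinate of $\Omega$, and $\theta_i$ is of bounded type. We need bounds which do not depend on $i$.

Put $Z_k=\{c+j\theta:c\in\Cr,\ 1\le j\le q_k\}+\Z$ and $t_k=q_k\theta-p_k=\pm\ell_k$. The components of $\R-Z_k$ are the \emph{bridges} of level $k$. They are shorter than $2\ell_{k-1}$, and an interval of length $\ell_{k-1}$ meets at most $C$ of them. A level $k$ chord is \emph{internal} if it lies in one bridge, and \emph{crossing} otherwise. If $V$ is a bridge and $J+t_k\subset V$, then $J+j\theta$ avoids $\Cr$ for $0\le j<q_k$. So Lemma \ref{one} gives, for $I\Subset J$ and $S\subset J\times J$,
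\begin{equation}\label{return}
[I+t_k:J+t_k]\ge[I:J]+N(I\times J),\qquad L(S+t_k)+N(S)\le L(S).
\end{equation}

\begin{lemma}\label{bridge}
Let $k>n_0$, let $D$ be an interval, and consider chords of level $k$.
\begin{itemize}
\item[1.] If $|D|\le2\ell_{k-1}$, the crossing chords whose span meets $D$ have mass at most $Cm_k$.
\item[2.] If $|D|\le\ell_k$, the internal chords with an endpoint in $D$ have mass at most $C$.
\item[3.] If $|D|\le2\ell_k$ and $\dist(D,Z_k)\le A\ell_k$ with $A\ge2$, the internal chords whose span meets $D$ have mass at most $C\log A$.
\item[4.] If $\dist(D,Z_k)\ge A\ell_k$ with $A\ge20$, then
$$N(D\times D)\le C\bigl(1+(m_k+w_{k-1})/A\bigr).$$
\end{itemize}
\end{lemma}

\begin{proof}
(1) Sort the chords according to the point $c+j\theta$ of $Z_k$ in their span with the least $j$. There are at most $C$ classes. By Lemma \ref{one}(2), translation by $-(j-1)\theta$ does not decrease the mass of a class, and it takes the class to chords counted in $m_k$.

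For (2) and (3), let $V$ be a bridge and $r\ge1$ an integer. Let $V_r$ be the set of its points at distance at least $(r-1)\ell_k$ from $\partial V$. We claim that for an interval $I\subset V_r$ with $|I|\le r\ell_k$,
\begin{equation}\label{fan}
L\bigl(I\times\{y\in V_r:\dist(y,I)\ge r\ell_k\}\bigr)\le4\log2 .
\end{equation}
Split the part of the second set to the right of $I$ into a near interval $J_1$ and a far interval $J_2$ of equal mass, and put $s=r\ell_k$. By \eqref{return}, translation by $-rt_k$ does not decrease mass. If $t_k>0$, apply \eqref{cross} to $I-s,\ I,\ J_1-s,\ J_2$. If $t_k<0$, apply it to $I,\ I+s,\ J_1,\ J_2+s$. In both cases $L(I\times J_1)\le\log2$. The left part is treated in the same way, and \eqref{fan} follows.

Assertion (2) is the case $r=1$. For (3), fix $z\in D$. By (2) we may discard the chords with an endpoint within $4\ell_k$ of $\{z\}\cup Z_k$. The others lie in the bridge $V$ containing $z$ and pass over $z$. For such a chord let $s$ be the distance from its pair of endpoints to $\{z\}\cup\partial V$, and let $r$ be the power of two with $2r\ell_k\le s<4r\ell_k$. For each $r$ these chords are covered by $C$ sets of the form \eqref{fan} and their reversals. Since $s\le(A+2)\ell_k$, only $C\log A$ values of $r$ occur.

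(4) Let $V\supset D$ be the bridge, and let $S\subset D\times D$ be the set of chords of length at least $4\ell_k$. By \eqref{return}, $N(S)\le L(S-(S+t_k))$, where the minus sign denotes the difference of sets. Each chord in this difference has an endpoint within $\ell_k$ of $\partial D$. So $N(S)\le C$ by (2).

To treat the shorter chords, cover $D$ by consecutive intervals $I_j=I_0+jt_k$ of length $\ell_k$. Continue the sequence in the direction of $t_k$ as long as it stays at distance $6\ell_k$ from $\partial V$. The shorter chords lie in $\bigcup I_j\times9I_j$. By \eqref{return},
$$[I_{j+1}:9I_{j+1}]\ge[I_j:9I_j]+N(I_j\times9I_j).$$
So their $N$-measure is at most $[I_j:9I_j]$ for each of the at least $A-10$ intervals $I_j$ beyond $D$. The chords counted in $[I_j:9I_j]$ are internal, or crossing, or of length at least $4\ell_{k-1}$. The first kind contribute $C$ for each $j$. The other two kinds contribute $C(m_k+w_{k-1})$ in total, by (1) and \eqref{long}. Averaging over $j$ finishes the proof.
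\end{proof}

\subsection{The mass over the critical values}

\begin{lemma}\label{gain}
Let $n\ge n_0$, and let $D_1,\dots,D_p$ be intervals of length at most $\ell_n$, disjoint modulo $1$, and at distance at least $10\ell_n$ from $\Cr$. Then $\sum_jN(D_j\times D_j)\le Cw_n$.
\end{lemma}

\begin{proof}
For $0\le j<q_{n+1}$ let $I_j$ and $J_j$ be the intervals about $j\theta$ of radii $\ell_n$ and $4\ell_n$. The $I_j$ cover the circle. Modulo $1$, the squares in question are covered by those sets $I_j\times J_j$ for which $J_j$ avoids $\Cr$. For such $j$, Lemma \ref{one}(1) bounds $N(I_j\times J_j)$ by $[I_{j+1}:J_{j+1}]-[I_j:J_j]$. There are at most $C$ other indices, and $0\le[I_j:J_j]\le2w_n$. So the sum telescopes to at most $Cw_n$.
\end{proof}

\begin{proposition}\label{window}
For $n_0\le r<n$ and $\eta>0$,
$$\sum_{r<k\le n}m_k\le C(w_r+w_{n+6})+\eta\sum_{r<k\le n+6}(m_k+w_{k-1})+C(\eta,n-r).$$
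The first constant does not depend on $\eta$, $r$ or $n$.
\end{proposition}

\begin{proof}
Fix a side and $c\in\Cr$. Put $n'=n+6$, so that $\ell_n>8\ell_{n'}$, and let
$$W=\{2\ell_n\le|x-c|\le4\ell_r\},\qquad W'=\{10\ell_{n'}\le|x-c|\le8\ell_r\}.$$
A chord over $c+\theta$ of level $k\in(r,n]$ has an endpoint in $W+\theta$. By Lemma \ref{one}(3), these chords have total mass at most $2\nu(W)$. A chord from $W$ to the complement of $W'$ either has length at least $4\ell_r$, or it ends within $10\ell_{n'}$ of $c$ and has length at least $4\ell_{n'}$. So by \eqref{long},
$$\nu(W)\le N(W'\times W')+C(w_r+w_{n'}).$$

We now partition $W'$. First cut it into at most $C$ intervals of length at most $\ell_r$. Suppose that at stage $k\in(r,n']$ we have $p$ intervals of length at most $\ell_{k-1}$. Set aside their parts at distance at least $A_k\ell_k$ from $Z_k$, which form at most $Cp$ intervals. Cut the rest into at most $CpA_k$ intervals of length at most $\ell_k$, and pass to the next stage. Choose $A_k\ge20$ to be a large multiple of $p/\eta$. By Lemma \ref{bridge}(4), the intervals $D$ set aside at stage $k$ satisfy
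$$\sum N(D\times D)\le Cp+\eta'(m_k+w_{k-1}),$$
where $\eta'$ is as small a multiple of $\eta$ as we wish. Lemma \ref{gain} applies to the intervals which remain after stage $n'$. The total number of intervals is at most $C(\eta,n-r)$. The proposition now follows from Lemma \ref{one}(4).
\end{proof}

\subsection{A capacity estimate}
The \emph{collar} is the annulus $E_i$ in the ring case, and $\{e^{-2\pi\sigma}<|z|\le1\}$ in the disk case. In the coordinate $(2\pi i)^{-1}\log z$ its universal cover is a horizontal strip. Glue the half-plane $\HH$ of each side to the corresponding boundary line. We obtain a simply connected Riemann surface $\Sigma$ with a locally conformal map $\pi:\Sigma\to\Sph$.

The \emph{box} over an interval $J$ is the part of the strip with angles in $J$. For an open interval $J$, let $\Sigma(J)$ be the disk formed by this box and the open half-planes. Given a side and a closed interval $I$, let $K(I)$ be the part of the box over $I$ within distance $|I|$ of the boundary line of that side. Put
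$$\kappa_n=\sup_{|I|=\ell_n}\capa(K(I),\Sigma(7I)),$$
where the supremum is also taken over the sides. By Douglas' formula \eqref{douglas}, $w_n\le C\kappa_n$.

\begin{lemma}\label{pull}
If $\sigma$ is small, $I\Subset J$ and $|J|\le\sigma$, then
$$\capa(K(I),\Sigma(J))\le d'\capa(K(I+\theta),\Sigma(J+\theta)).$$
Here $d'=d$ if $J$ contains a critical angle of some side, and $d'=1$ otherwise.
\end{lemma}

\begin{proof}
Let $\Sigma'$ be the component of $\{(z,w)\in\Sph\times\Sigma(J+\theta):g(z)=\pi(w)\}$ which contains the natural copy of the box over $J$. The projection $\Sigma'\to\Sigma(J+\theta)$ is proper. It is branched only over the box, and points with $z\in P$ lie over the box.

By an isotopy fixing the box, $\Sigma(J+\theta)$ shrinks to a thin neighborhood $U$ of the box on which $\pi$ is injective. So $\Sigma'$ is homeomorphic to a component $U'$ of $g^{-1}(\pi U)$, with the same degree and the same points of $P$. Apply Lemma \ref{top}(2) in the topological model. If $\sigma$ is small, $U'$ is simply connected and contains no point of $Q$ and no critical point off $E_i$. Since $g$ is injective on $E_i$, the set $U'$ meets $P$ only in the box over $J$. Hence the degree is at most $d'$.

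The components of the complement of that box in $\Sigma'$ are simply connected and project into $\Sph-P$. So the projection $\Sigma'\to\Sph$ lifts to a holomorphic map $\Sigma'\to\Sigma(J)$ which is the identity on the box. Pulling back multiplies Dirichlet integrals by the degree, and holomorphic maps do not increase capacity.
\end{proof}

\begin{proposition}\label{capest}
For $n\ge n_0$,
$$\kappa_n\le C\Bigl(\tau^nw_{n_0}+\sum_{k>n_0}\tau^{|k-n|}(m_k+e_k)\Bigr).$$
\end{proposition}

\begin{proof}
\emph{Step 1: choice of position.} Let $|I|=\ell_n$. The intervals $7I+j\theta$, $0\le j<q_{n+1}$, cover each point of the circle at most $8$ times. By Lemma \ref{pull}, at the cost of a constant factor we may replace $I$ by any one of the intervals $I+j\theta$.

Let $\lambda(J)$ be the mass of the chords of length at least $4\ell_n$ which start in $J$, summed over the sides. By \eqref{long} and Lemma \ref{bridge}(1),(2),
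$$\lambda([0,1))\le Cw_{n_0}+C\sum_{n_0<k\le n}\Bigl(\frac{m_k}{\ell_{k-1}}+\frac1{\ell_k}\Bigr).$$
Since $1/q_{n+1}<2\ell_n$, we can choose the position so that
\begin{equation}\label{position}
\lambda(7I)\le C\Bigl(1+\tau^nw_{n_0}+\sum_{n_0<k\le n}\tau^{n-k}m_k\Bigr).
\end{equation}

\emph{Step 2: the boundary function.} For each $k$ choose an outer critical angle $c$ which attains the minimum $\delta_k$ (any critical angle in the disk case). Put $Y_k=\{c+j\theta:1\le j\le q_k\}+\Z$. This set is within $\ell_k$ of $c+\Z/q_k$, and $1/q_k<4a_{k+1}\ell_k$. Hence, for each side,
\begin{equation}\label{near}
\dist(y,Z_k)\le(2+4a_{k+1}\delta_k)\ell_k\qquad(y\in Y_k).
\end{equation}

The gaps of $Y_k$ have length at most $\ell_{k-1}+\ell_k$. So every interval of length $\ell_k$ contains an interval of length $\ell_{k+1}+\ell_{k+2}$ at distance at most $\ell_{k+1}$ from $Y_{k+1}$. This in turn contains an interval of length $2\ell_{k+2}$ at distance at most $\ell_{k+2}$ from $Y_{k+2}$. Cut the last interval in half and repeat with both halves.

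Start this construction with the middle thirds of the two components of $7I-I$. Give each middle third measure $1$, and divide the measure equally at each cut. We obtain a measure $\mu$ with the following properties for all $k>n$.
\begin{itemize}
\item[i.] An interval of length $\ell_{k-1}$ has measure at most $C\tau^{k-n}$.
\item[ii.] The support of $\mu$ is covered by $C\tau^{n-k}$ intervals of length at most $2\ell_k$, each at distance at most $2\ell_k$ from $Y_k$.
\end{itemize}
Let $u$ be the continuous function with $u=1$ on $I$, $u=0$ off $7I$, and $|du|=\mu$.

\emph{Step 3: the half-planes.} Extend $u$ harmonically to $\HH$ and apply \eqref{douglas}. The chords of length at least $4\ell_n$ contribute at most $C\lambda(7I)$. For a chord of level $k>n$ we have $|u(x)-u(y)|\le C\tau^{k-n}$, and this difference vanishes unless the span meets one of the intervals in (ii). By \eqref{near} and Lemma \ref{bridge}(1),(3), the chords whose span meets a given one of them have mass at most $C(m_k+e_k)$. So level $k$ contributes at most $C\tau^{k-n}(m_k+e_k)$.

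\emph{Step 4: the strip.} Let $y$ be the distance from the boundary line of the given side. Let $\varepsilon=\varepsilon_i$ in the ring case and $\varepsilon=\infty$ in the disk case. Let $\chi(y)$ be $1$ for $y\le\ell_n$, $0$ for $y\ge2\ell_n$, and linear in between. At the point $(x,y)$ take $\chi(y)$ times the average of $u$ over $[x-r,x+r]$, where $r=\min\{y,\varepsilon-y,\ell_n/2\}$. The gradient of the average is at most $C\mu([x-r,x+r])/r$. So the Dirichlet integral over the strip is at most
$$C+C\int_0^{\min\{\varepsilon,\ell_n\}}\sup_x\mu([x-r,x+r])\frac{dr}r
\le C+C\sum_{k>n,\ \ell_k<\varepsilon}\tau^{k-n}\log(1+a_{k+1}).$$
In the disk case $\log(1+a_{k+1})\le2e_k$. In the ring case $\ell_k<\varepsilon$ forces $k>i$, and then $a_{k+1}=1$. On the second half-plane, if there is one, we take $\chi(\varepsilon)$ times the harmonic extension of $u$. Step 3 applies to it as well.

The resulting function is continuous, equals $1$ on $K(I)$, and tends to $0$ at the boundary of $\Sigma(7I)$. It is in $W^{1,2}$ across the boundary lines, because their images are quasi-circles. Adding up the estimates and using \eqref{position} proves the proposition.
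\end{proof}

\subsection{The deep levels}

\begin{lemma}\label{deep}
There is $\rho\in(\tau,1)$, depending only on $f$, such that for $n\ge n_0$,
$$\kappa_n\le C(\rho^nw_{n_0}+b_n),\qquad\text{where } b_n=\sum_k\rho^{|k-n|}e_k .$$
\end{lemma}

\begin{proof}
Let $R\ge8$ be an integer to be chosen. Put $\rho=2^{-1/R}$ and $\beta_n=\rho^nw_{n_0}+b_n$, so that $\beta_{n\pm1}\le\beta_n/\rho$. In this proof $C$ does not depend on $R$, and sums run over the indices for which the terms are defined. Put
$$S_n=\sum_{|k-n|\le R}m_k,\qquad M=\sup_{n>n_0}S_n/\beta_n<\infty .$$
For $R\le j<2R$, apply Proposition \ref{window} with $\eta=1/R$ to the range from $\max\{n_0,n-j-1\}$ to $n+j$. Each of these ranges contains all the terms of $S_n$. Averaging over $j$ gives
$$S_n\le\frac CR\sum_{|k-n|\le3R}(w_k+m_k)+C(R)\beta_n .$$
By Proposition \ref{capest}, the last sum is at most
$$C\sum_k\tau^{\max\{0,\,|k-n|-3R\}}m_k+C(R)\beta_n .$$
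Group the indices $k$ into blocks of length $R$. The $j$-th block from $n$ has $\sum m_k\le C2^{|j|}M\beta_n$, and its weight is at most $C4^{-|j|}$. Hence $M\le CM/R+C(R)$. Fix $R$ with $C/R\le1/2$. Then $m_k\le C(R)\beta_k$, and Proposition \ref{capest} gives the lemma.
\end{proof}

\subsection{The top level}

\begin{proposition}\label{bound}
For all large $i$ and all $n\ge n_0$ we have $\kappa_n\le Cb_n$.
\end{proposition}

\begin{proof}
By Lemma \ref{deep} it suffices to bound $w_{n_0}$. Since $Q$ is polar, the excursions in $\HH$ which start on $\R$, taken modulo $1$, project to the excursions in $\Omega$. Let $L_\Omega$ and $N_\Omega$ be the corresponding measures on $(\R/\Z)^2$. The inequality \eqref{cross} and Lemma \ref{one}(4) hold for them, with the same proofs.

Call an excursion in $\Omega$ \emph{$n$-winding} if its endpoints are less than $4\ell_n$ apart but its lift has length at least $4\ell_n$. We claim that
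\begin{equation}\label{wind}
\text{the $n$-winding excursions have mass at most }Cw_n+C(n).
\end{equation}
Cut the circle into arcs $I$ of length between $\ell_n/2$ and $\ell_n$, and let $I^*$ be the $4\ell_n$-neighborhood of $I$. For at most $C$ of these arcs, the hyperbolic half-plane of $\Omega$ over $I^*$ meets $Q$. For those we use \eqref{long}.

For any other arc, map $\Omega$ onto the upper half-plane so that $I^*$ becomes $(0,\infty)$. The points of $Q\cap\Omega$ then lie in the second quadrant. Join each of them to the negative axis by an arc of a circle centered at $0$. An $n$-winding excursion from $I$ must hit one of these arcs. By scale invariance, the excursions from $(0,\infty)$ which hit such an arc have mass at most an absolute constant. This proves \eqref{wind}.

Let $F_n$ and $F_n'$ be the sets of angles at distance at least $16\ell_n$ and $10\ell_n$ from $\Cr$, respectively. By \eqref{long}, $\nu(F_n)\le N_\Omega(F'_n\times F_n')+Cw_n$. Cut $F'_n$ into arcs of length at most $\ell_n$. Lemma \ref{one}(4), Lemma \ref{gain} and \eqref{wind} give
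$$\nu(F_n)\le Cw_n+C(n).$$
An excursion in $\Omega$ which avoids $g^{-1}(P)$ is mapped by $g$ to an excursion in $\Omega$. So for arcs $I,I'$ at distance at least $4\ell_n$, using \eqref{long} for $I-F_n$, we get
\begin{equation}\label{almost}
L_\Omega(I\times I')\le L_\Omega((I+\theta)\times(I'+\theta))+Cw_n+C(n).
\end{equation}

Let $n'\ge n_0+2$ and $n\ge n'+2$. Let $I,I'$ be arcs of length $\ell_{n'}$ at distance at least $2\ell_{n'}$. Choose $0<j\le q_{n'+3}$ with $j\theta\in[\ell_{n'},2\ell_{n'}]$ modulo $1$. Then $I,\ I+j\theta,\ I',\ I'+j\theta$ are in cyclic order. By \eqref{cross} and \eqref{almost},
$$L_\Omega(I\times I')\le C(n')w_n+C(n).$$
An excursion counted in $w_{n_0}$ is either $n'$-winding or has its endpoints in one of $C(n')$ such pairs of arcs. Therefore
$$w_{n_0}\le Cw_{n'}+C(n')w_n+C(n).$$
Insert Lemma \ref{deep}. Choose first $n'$ and then $n$ so large that the total coefficient of $w_{n_0}$ on the right is at most $1/2$. These choices depend only on $f$, and so do $q_{n'+3}$ and the bounds for $1/\ell_n$ once $i$ is large. Hence $w_{n_0}\le C$.
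\end{proof}

\section{The Compactness of $\{g_i\}$}

We restore the index $i$ and pass to subsequences freely.

\subsection{Convergence of the rotation sets}

\begin{lemma}\label{curve}
There is an embedding $\gamma:E\to\Sph$, holomorphic in the interior, such that $\phi_i|E_i\to\gamma$ uniformly. In the ring case this means that $\phi_i(z)$ is uniformly close to $\gamma(z/|z|)$. For $q\in Q$, the points $\phi_i(q)$ converge to a point $\gamma(q)\notin\gamma(E)$.
\end{lemma}

\begin{proof}
By \eqref{cond}, $\sum_{n\le N}b_n=O(N)$. So $b_n$ is bounded on an infinite set of levels, which we call \emph{good}. Let $I$ have length $\ell_n$ with $n$ good. Let $K_i(I)\subset\Sph$ be the image of $K(I)$ for the outer side. Let $F_i(I)$ be the image of $E_i$ with the box over $7I$ removed. Both are continua, and $\diam F_i(I)\ge1/C$ by the normalization. The map $\pi$ does not increase capacity. So Proposition \ref{bound} and Teichm\"uller's estimate give
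\begin{equation}\label{turn}
\diam K_i(I)\le C\dist(K_i(I),F_i(I)).
\end{equation}

Choose intervals $I_1,\dots,I_M$ of good levels with a common center, such that the closure of $7I_{j+1}$ lies in the interior of $I_j$. Let $y_j$ be the image of an endpoint of $I_j$. By \eqref{turn}, the points $y_j$ are pairwise at distance at least $\diam K_i(I_M)/C$. Comparing areas, $\diam K_i(I_M)\le C/\sqrt M$. In the ring case $K(I_M)$ is the whole box over $I_M$ when $i$ is large. So in both cases the boundary maps are equicontinuous, and we obtain a continuous limit $\gamma$ on $\T$. In the ring case the whole ring converges to it.

Suppose that $\gamma(x)=\gamma(y)$ with $x\ne y$. By \eqref{turn}, $\gamma$ is constant near $x$. The same holds at every point of this fiber, so the fiber is open and closed. This contradicts the normalization. Hence $\gamma|\T$ is injective. In the disk case the convergence extends to $\overline\Delta$ by the maximum principle, and the limit is a conformal homeomorphism.

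Finally suppose that $\phi_i(q)\to\gamma(x)$ with $x\in\T$. Take an interval $I$ of a good level, centered at $x$, such that two of the three normalizing angles lie outside $7I$. The map $\pi$ sends $\Sigma(7I)$ into the sphere punctured at $\phi_i(q)$ and at these two points. By Gr\"otzsch's estimate, $K(I)$ has bounded hyperbolic diameter in $\Sigma(7I)$. But its image contains a point which tends to $\gamma(x)$ and another which does not. So the hyperbolic diameter of the image in the thrice punctured sphere tends to infinity. This is a contradiction.
\end{proof}

\subsection{Analysis of short simple closed geodesics}
Let $S$ consist of $Q$ and the three normalizing points. Let $S^m_i\subset P_i$ consist of $S$, $f_i^m(S)$, and the critical values of $f_i^m$. Its cardinality is bounded for fixed $m$, and we may assume that its image under $\phi_i$ converges.

\begin{lemma}\label{small}
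Let $z\in\gamma(E)$ and $m\ge1$, and let $O$ be a small round disk about $z$. For large $i$, every component of $g_i^{-m}(O)$ is simply connected and contains at most one point of $\phi_i(S)$.
\end{lemma}

\begin{proof}
Take $O$ so small that $z$ is the only possible limit point of $\phi_i(S_i^m)$ in $\overline O$. By Lemma \ref{curve}, the points of $S_i^m$ whose images tend to $z$ lie in a small closed disk in $E_i$ whose image is contained in $O$. Thicken it to a small Jordan disk $U$ with $\phi_i(\overline U)\subset O$. There are no marked points in $O-\phi_i(U)$. So the components of the preimages of $O$ and of $\phi_i(U)$ have the same topology and contain the same points of $\phi_i(S)$. Apply Lemma \ref{top}(2) to $U$.
\end{proof}

\begin{lemma}\label{distinct}
The points $\gamma(q)$, $q\in Q$, are distinct.
\end{lemma}

\begin{proof}
We follow \cite[\S8]{DH}. Suppose not. Let $\Gamma_i\neq\emptyset$ be the set of the simple closed geodesics of $\Sph-\phi_i(S)$ whose lengths tend to zero. We may assume that the lengths of all the others are bounded below. Each curve of $\Gamma_i$ surrounds a collapsing subset of $\phi_i(Q)$. By Lemma \ref{curve} it can be represented off $\phi_i(E_i)$. For such curves, homotopy rel $\phi_i(S)$ and rel $\phi_i(P_i)$ agree.

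The map $g_i^m$ is a covering of $\Sph-\phi_i(S_i^m)$, and its domain is contained in $\Sph-\phi_i(S)$. A geodesic of $\Sph-\phi_i(S_i^m)$ whose length tends to zero is of one of two kinds. Either it surrounds a collapsing subset of $\phi_i(Q)$, or it surrounds a set which collapses to a point of $\gamma(E)$. Those of the first kind correspond bijectively to the curves of $\Gamma_i$, and by Theorem A.4 the reciprocal lengths agree up to $O(1)$. By Lemma \ref{small}, the preimages of those of the second kind are trivial or peripheral in $\Sph-\phi_i(S)$.

Taking $m=1$, we see that the preimages of the curves of $\Gamma_i$ are short. So $\Gamma_i$ is stable. Only finitely many transition matrices are possible, so we may assume that the matrix $A$ does not depend on $i$. By Lemma \ref{top}(1) its spectral radius is less than $1$. Choose $m$ with $\|A^m\|\le1/2$.

Let $x_i$ be the vector of the reciprocal lengths of the curves of $\Gamma_i$. Apply Theorem A.4 to the inclusion of $\Sph-g_i^{-m}(\phi_i(S_i^m))$ in $\Sph-\phi_i(S)$. Each geodesic in the resulting sum whose length tends to zero covers a geodesic of the first kind, and the other geodesics contribute $O(1)$. Hence $x_i\le A^mx_i+O(1)$ componentwise. So $x_i$ is bounded, which is a contradiction.
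\end{proof}

\begin{lemma}\label{limit}
The maps $g_i$ converge uniformly to a rational map $g$ of degree $d$, and $g\circ\gamma=\gamma\circ f$ on $P$.
\end{lemma}

\begin{proof}
The $g_i$ converge to a rational map $g$ away from a finite set of points at which the degree drops. Since $g_i\circ\phi_i=\phi_i\circ R_{\theta_i}$ on $E_i$, the map $g$ is not constant. Suppose that the degree drops at $z$. Let $O$ be a small disk about $g(z)$. By Lemmas \ref{small} and \ref{distinct}, the components of $g_i^{-1}(O)$ are simply connected for large $i$. One of them contains a fixed small circle about $z$, and hence one of the two disks bounded by this circle. But $g_i$ takes values outside $O$ in the inner disk, because the degree drops at $z$. It does so in the outer disk too, because $g$ is not constant. This contradiction proves the convergence. The identity follows by passing to the limit.
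\end{proof}

\section{The Candidate Rational Map}

\subsection{Perturbing $\phi_i$ and $\psi_i$}

\begin{proposition}\label{real}
The map $g$ realizes $f$, with $\phi=\psi=\gamma$ on $P$.
\end{proposition}

\begin{proof}
Fix a large $i$. Let $\alpha:S^2\to S^2$ be a map close to the identity which fixes $Q$ and takes $S^2-E_i$ homeomorphically onto $S^2-E$. On $E_i$ let it be $R_{\theta-\theta_i}$ in the disk case, and $z\mapsto R_{\theta-\theta_i}(z/|z|)$ in the ring case. By construction, $\alpha\circ f_i=f$ on $Q$, and $\alpha$ takes the critical values of $f_i$ to those of $f$.

By Lemmas \ref{curve} and \ref{distinct} there is likewise a map $\beta:\Sph\to\Sph$ close to the identity, injective off $\phi_i(E_i)$, with $\beta\circ\phi_i=\gamma\circ\alpha$ on $P_i$. To construct it, use Rad\'o's theorem that the Riemann maps of the sides converge uniformly on the closed disk. The map $\beta$ takes the critical values of $g_i$ to those of $g$. The fibers of $\alpha$ and $\beta$ are points or short arcs, and $\phi_i$ matches them. So $\phi\circ\alpha=\beta\circ\phi_i$ defines a homeomorphism $\phi$ with $\phi|P=\gamma$.

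Next we lift $\alpha$ to a map $\alpha'$ close to the identity with $f\circ\alpha'=\alpha\circ f_i$. Away from small disks about the critical points of $f$, use the nearby local inverse of $f$. In such a disk, write $f=z^D$. The fiber of $\alpha$ over $0$ contains all the nearby critical values of $f_i$. Hence the zero set of $\alpha\circ f_i$ in the disk is connected. Since $\alpha\circ f_i$ has winding number $D$ on the boundary, its $D$-th root is single-valued, and this extends $\alpha'$. The fibers of $\alpha'$ are the components of the fibers of $\alpha\circ f_i$.

In the same way we obtain $\beta'$ with $g\circ\beta'=\beta\circ g_i$. Since $\beta\circ g_i\circ\psi_i=\phi\circ\alpha\circ f_i$, the map $\psi_i$ matches the fibers of $\alpha'$ with those of $\beta'$. So $\psi\circ\alpha'=\beta'\circ\psi_i$ defines a homeomorphism $\psi$, and $g\circ\psi=\phi\circ f$.

On $E_i$, the maps $\alpha'$ and $R_\theta^{-1}\circ\alpha\circ R_{\theta_i}$ are lifts of the same map. They agree away from the small disks, and hence everywhere by continuation. Likewise $\beta'\circ\phi_i=\gamma\circ\alpha'$ on $E_i$. Since the lifts are close to the identity, $\alpha'(q)=q$ and $\beta'(\phi_i(q))=\gamma(q)$ for $q\in Q$. Thus $\psi=\gamma=\phi$ on $P$.

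It remains to compare $\phi$ and $\psi$ on each closed side. This is a disk with marked points, and the two maps agree on its boundary. By Artin's theorem, they are isotopic rel the boundary and the marked points if they induce the same map on the fundamental group of the punctured disk, based at a boundary point. We identify nearby base points along short boundary arcs. The fibers of $\alpha'$ and $\beta'$ over the marked points are small and cellular, so deleting them in place of the points does not change the groups. The maps $\alpha$ and $\alpha'$ are both close to the identity, so they agree up to homotopy on a fixed system of generators. Thus they induce the same isomorphism, and so do $\beta$ and $\beta'$. Finally $\phi_i$ and $\psi_i$ are isotopic rel $P_i$. The two defining equations now give $\phi_*=\psi_*$.
\end{proof}

\subsection{Proof of Theorem A}
Sufficiency is Proposition \ref{real}.

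Conversely, let $g$ realize $f$. Then $\phi(\T)\subset P_g$, so $P_g$ is infinite. The boundary of a rotation domain lies in $P_g$. Hence a rotation domain other than $\phi(\Delta)$ in the disk case would have to be the image of a side. This is impossible, since $g$ is not injective on that side. In particular $\phi(\T)$ is a Herman curve when $E=\T$. By Theorem A.3, $f$ has no Thurston obstruction.

Suppose now that $\theta$ is of bounded type. Then $b_n$ is bounded, so \eqref{turn} holds at every level $n\ge n_0$. In the limit, $\diam\gamma(I)\le C\dist(\gamma(I),\gamma(\T-7I))$. Let $x,y,z$ be nearby angles with $|x-y|\le|x-z|$, and let $n$ be least with $8\ell_n\le|x-z|$. Cover $[x,y]$ by boundedly many consecutive intervals $I_1\ni x,I_2,\dots$ of length $\ell_n$. For each $j$, one of $x$ and $z$ lies outside $7I_j$. Hence
$$\diam\gamma(I_j)\le C\Bigl(|\gamma(x)-\gamma(z)|+\sum_{j'<j}\diam\gamma(I_{j'})\Bigr).$$
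By induction, $|\gamma(x)-\gamma(y)|\le C|\gamma(x)-\gamma(z)|$. For an embedding of the circle this implies quasisymmetry. \qed

\subsection{Proofs of Theorems B and C}
Under the hypothesis of Theorem B, we have $c-c'=j\theta$ modulo $1$ for some outer angle $c$, inner angle $c'$ and integer $j$. Then $a_{k+1}\delta_k\le|j|a_{k+1}\ell_k\le|j|$. So $e_k$ is bounded and \eqref{cond} holds.

In general $\sum_{k\le n}e_k\le\log q_{n+1}+O(n)$. So \eqref{cond} holds when $\log q_n=O(n)$, and by L\'evy's theorem this is the case for almost every $\theta$. Both theorems now follow from Theorem A. \qed

\section{Appendix}

\subsection{Results on rational maps}
The definitions of \S1 apply without change when $E$ is a closed round annulus.

\begin{Aone}[{\cite[Theorem A]{Z1}}]
Let $\theta$ be of bounded type. A map in $R_\theta^{top}(\overline\Delta)$ with no Thurston obstruction is realized by a rational map whose Siegel disk is bounded by a quasi-circle.
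\end{Aone}

\begin{Atwo}[{\cite[Theorem 2.11]{W}}]
Let $\theta$ be of bounded type and let $E$ be a closed round annulus. A map in $R_\theta^{top}(E)$ with no Thurston obstruction is realized by a rational map.
\end{Atwo}

The boundary curves of the resulting Herman ring are quasi-circles, by \cite{Z2} and Shishikura's surgery; see \cite[\S2.1]{L1}.

\begin{Athree}[{\cite[Theorem B.4]{M}}]
Let $g$ be a rational map with $P_g$ infinite. The transition matrix of a multicurve in $\Sph-P_g$ has spectral radius at most $1$. Equality requires that the multicurve contain a curve lying in a Siegel disk or a Herman ring.
\end{Athree}

\subsection{Short geodesics and capacity}

\begin{Afour}[{\cite[\S\S6--7]{DH}}]
Fix $0<l_0<\log(\sqrt2+1)$. On a hyperbolic surface $X$, closed geodesics shorter than $l_0$ are multiples of simple ones, and distinct simple ones are disjoint. Let $X'$ be $X$ with $p$ points removed, and let a simple closed geodesic of $X$ have length $l$. Let $l_j'$ be the lengths of the simple closed geodesics of $X'$ which are shorter than $l_0$ and homotopic to it in $X$. Then $|1/l-\sum_j1/l'_j|\le C(p,l_0)$.
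\end{Afour}

For a compact set $K$ in a Riemann surface $U$, $\capa(K,U)$ is the infimum of the Dirichlet integrals of the compactly supported functions which are at least $1$ on $K$. It does not increase under non-constant holomorphic maps \cite[Theorem II.10.10]{R}. If $K$ is a continuum in a disk, an upper bound on the capacity bounds its hyperbolic diameter (Gr\"otzsch). If $K$ and $F=\Sph-U$ are continua, it bounds $\min\{\diam K,\diam F\}/\dist(K,F)$ (Teichm\"uller). Finally, the harmonic extension of a continuous function $u$ on $\partial\HH$ satisfies Douglas' formula
\begin{equation}\label{douglas}
\int_\HH|\nabla u|^2=\frac1{2\pi}\iint|u(x)-u(y)|^2\,dL(x,y).
\end{equation}

\begin{thebibliography}{DLZ}
\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.
\bibitem[DLi]{DLi} D. Dudko and W. R. Lim, \emph{Uniform bounds for bubbles of neutral quadratic polynomials}, arXiv:2609.15500.
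\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo and R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.
\bibitem[DL]{DL} D. Dudko and M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.
\bibitem[K]{K} J. Kahn, \emph{A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics}, arXiv:math/0609045.
\bibitem[La]{La} G. F. Lawler, \emph{Conformally Invariant Processes in the Plane}, Amer. Math. Soc., 2005.
\bibitem[L1]{L1} W. R. Lim, \emph{A priori bounds and degeneration of Herman rings with bounded type rotation number}, arXiv:2302.07794.
\bibitem[L2]{L2} W. R. Lim, \emph{Rigidity of J-rotational rational maps and critical quasicircle maps}, arXiv:2308.07217.
\bibitem[M]{M} C. T. McMullen, \emph{Complex Dynamics and Renormalization}, Princeton Univ. Press, 1994.
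\bibitem[PZ]{PZ} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004), 1--52.
\bibitem[R]{R} S. Rickman, \emph{Quasiregular Mappings}, Springer, 1993.
\bibitem[S]{S} G. \'Swi\k{a}tek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988), 109--128.
\bibitem[W]{W} X. Wang, \emph{A decomposition theorem for Herman maps}, arXiv:1203.5563.
\bibitem[Ya]{Ya} F. Yang, \emph{Rational maps with smooth degenerate Herman rings}, arXiv:2207.06770.
\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).
\bibitem[Z1]{Z1} G. Zhang, \emph{Dynamics of Siegel rational maps with prescribed combinatorics}, arXiv:0811.3043.
\bibitem[Z2]{Z2} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011), 421--466.
\bibitem[Z3]{Z3} G. Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881.
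\end{thebibliography}

\end{document}
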